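\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\remark{\noindent{\bf Remark. }}
\def\ee{\mathbb{E}}
\def\pp{\mathbb{P}}
\def\rr{\mathbb{R}}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\Ent{\operatorname{Ent}}
\def\Var{\operatorname{Var}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\P{\mathcal{P}}

\title{\bf The rate function for lower deviations\\ in the Ising SK model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute, on the scale $\e^{-N^2}$, the probability that the free energy of the Sherrington-Kirkpatrick model with Ising spins lies below any given level. The result holds at every temperature and for the ground state energy. The rate function is the minimum of the large deviation functional of the GOE spectrum over those spectral measures whose orthogonally invariant spin glass has free energy below that level. Conditionally on the deviation, the coupling matrix is asymptotically a deterministic function of a GOE matrix. We also find the negative moments of order $N$ of the partition function, and the mean square overlap in the corresponding tilted ensemble.
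\end{abstract}

\section{Introduction}

The Sherrington-Kirkpatrick (SK) model \cite{SK} without magnetic field assigns to $\sigma\in\{\pm1\}^N$ the energy
\[
H_J(\sigma)=\sum_{i<j}J_{ij}\sigma_i\sigma_j .
\]
The symmetric matrix $J$ is drawn from the Gaussian Orthogonal Ensemble (GOE), whose law $\gamma$ has density proportional to $\exp(-\frac N4\tr J^2)$. The partition function and the free energy at inverse temperature $\beta$ are
\begin{equation}
Z_\beta(J)=2^{-N}\sum_\sigma \e^{\beta H_J(\sigma)},\qquad F_\beta(J)=\frac1{\beta N}\log Z_\beta(J),
\end{equation}
and $F_\infty(J)=N^{-1}\max_\sigma H_J(\sigma)$ is the ground state energy. The limit of $F_\beta$ is given by the Parisi formula \cite{guerra,talagrand}.

If the hypercube is replaced by a sphere, the free energy depends only on the eigenvalues of the interaction, and random matrix theory gives very precise information. At low temperature, Baik and Lee \cite{baiklee} found Tracy-Widom fluctuations for the free energy, and Landon and Sosoe \cite{LS} expressed the fluctuations of the overlap through the Airy$_1$ point process. The large deviations of the spherical ground state energy are those of the top eigenvalue \cite{BDG,DM}. Raising it moves one eigenvalue and has probability $\e^{-cN}$. Lowering it moves the whole spectrum and has probability $\e^{-cN^2}$, where $c$ is found by minimizing the functional of Ben Arous and Guionnet \cite{BAG} under a constraint.

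With Ising spins the eigenvectors matter. At low temperature $\log Z_\beta$ fluctuates on the scale $N^{1/6+o(1)}$ \cite{OAIscale}, in contrast with the spherical $N^{1/3}$. Upper deviations have speed $N$ and are described by constrained Parisi formulas \cite{CGKLM,AL}. For lower deviations, Parisi and Rizzo \cite{PR} predicted the speed $N^2$ and studied the rate function near the typical value by a loop expansion in replica space. This expected asymmetry is also discussed in \cite{CGKLM}. Huang and Sellke \cite{HS} proved lower tail bounds of speed $N^2$ for mixed spherical models. We know of no earlier formula for the rate function in the Ising case.

In this paper we find the rate function. It turns out that the random matrix description, which fails for typical fluctuations, is exact for lower deviations: the cheapest way to lower the free energy is to deform the spectrum and leave the eigenvectors Haar distributed. This is not a consequence of concentration on the orthogonal group. Standard concentration bounds for $F_\beta$ have speed $N$ only. Moreover, the eigenvectors do compete on the scale $N^2$. With probability $\e^{-CN^2}$ they are close to the coordinate vectors, and then $F_\beta$ is close to zero. We have to show that no such strategy is ever better.

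The free energy for Haar eigenvectors and a prescribed spectrum was studied by the replica method in \cite{MPR}, and was determined at all temperatures in the recent preprint \cite{OAI}. That result, stated as Theorem \ref{thm:oai} below, is an essential input. It concerns typical eigenvectors. Our main new step is a symmetrization inequality which compares it with the exponentially rare matrices produced by conditioning.

\section{Main results}

Throughout, $G$ is a GOE matrix, $\rho$ is the semicircle law on $[-2,2]$, and $g_\#\rho$ is its image under a map $g$. We write $\tau=N^{-1}\tr$, and $\|\cdot\|$ is the operator norm. The letter $\nu$ denotes a compactly supported probability measure on $\rr$. Its cost as a GOE spectrum is
\begin{equation}
I(\nu)=\frac14\int x^2\,\nu(\d x)-\frac12\iint\log|x-y|\,\nu(\d x)\nu(\d y)-\frac38 .
\end{equation}

We next define the free energy of $\nu$, following \cite{OAI}. Let $\lambda_+$ be the top of the support. For $x>0$, let $b_\nu(x)>\lambda_+$ solve $\int(b-\lambda)^{-1}\nu(\d\lambda)=x$, and set $b_\nu(x)=\lambda_+$ if there is no solution. The function $R_\nu(x)=b_\nu(x)-1/x$ extends continuously to $x=0$.

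For a nondecreasing $h:(0,1)\to[0,H]$, put $\zeta(u)=|\{s:h(s)\le u\}|$, solve the Parisi equation
\begin{equation}\label{eqn:pde}
\partial_u\Psi+\tfrac12\big(\Psi_{yy}+\zeta(u)\Psi_y^2\big)=0,\qquad \Psi(H,y)=\log\cosh y-H/2,
\end{equation}
and set $\ell(h)=\Psi(0,0)$. This does not depend on the bound $H$. For a nondecreasing $p:(0,1)\to[0,1]$, let
\[
S(p)=\sup_h\Big\{\ell(h)+\frac12\int_0^1ph\Big\},\qquad D_p(r)=1-\int_0^1\max(p(s),r)\,\d s .
\]
Finally, define
\begin{equation}\label{eqn:P}
\P(\nu)=\inf_p\Big\{S(p)+\frac12\int_0^1R_\nu(D_p(r))\,\d r\Big\},\qquad
P_\beta(\nu)=\frac1\beta\P(\nu^\beta)-\frac12\int x\,\nu(\d x),
\end{equation}
where $\nu^\beta$ is the dilation of $\nu$ by $\beta$. Then $P_\beta(\nu)$ is the limit of $F_\beta$ for matrices with spectrum $\nu$ and Haar eigenvectors. Since
\begin{equation}\label{eqn:zeroT}
0\le F_\beta\le F_\infty\le F_\beta+\beta^{-1}\log2,
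\end{equation}
the limit $P_\infty=\lim_{\beta\to\infty}P_\beta$ exists and plays the same role for $F_\infty$.

\begin{thm}\label{thm:ldp}
For every $\beta\in(0,\infty]$ and every $x>0$,
\begin{equation}\label{eqn:ldp}
\lim_{N\to\infty}\frac1{N^2}\log\pp\big[F_\beta(G)\le x\big]=-\min\big\{I(\nu):P_\beta(\nu)\le x\big\}.
\end{equation}
The minimizer is unique and equals $(g_*)_\#\rho$ for a nondecreasing $1$-Lipschitz function $g_*$ depending on $\beta$ and $x$.
\end{thm}

The functional $I$ vanishes only at $\rho$, so the minimum is positive exactly when $x$ is below the typical value $P_\beta(\rho)$. For the spherical ground state, the constraint in \eqref{eqn:ldp} would read $\lambda_+/2\le x$, which is the problem solved in \cite{DM}.

Our second result describes the couplings that realize the deviation.

\begin{thm}\label{thm:cond}
Let $J$ have the law of $G$ conditioned on $F_\beta(G)\le x$. Then $J$ can be coupled with an unconditioned GOE matrix $G$ so that
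\begin{equation}\label{eqn:coupling}
\lim_{N\to\infty}\ee\,\tau\big((J-g_*(G))^2\big)=0 .
\end{equation}
In particular, the empirical spectral measure of $J$ converges in probability to the minimizer in \eqref{eqn:ldp}.
\end{thm}

In the language of replicas, lower deviations correspond to a negative number of replicas proportional to $N$. Let $\langle\cdot\rangle$ denote the Gibbs average and $R_{12}=N^{-1}\sigma^{(1)}\cdot\sigma^{(2)}$ the overlap of two independent samples.

\begin{thm}\label{thm:moments}
For $\beta\in(0,\infty)$ and $a>0$,
\begin{equation}
\lim_{N\to\infty}\frac1{N^2}\log\ee\,Z_\beta(G)^{-aN}=-\min_\nu\big\{I(\nu)+a\beta P_\beta(\nu)\big\}.
\end{equation}
The minimizer is unique and has the form $\nu_*=(g_*)_\#\rho$ with $g_*$ nondecreasing and $1$-Lipschitz. If $J$ has law proportional to $Z_\beta^{-aN}\gamma$, then \eqref{eqn:coupling} holds, and the Gibbs measure of $J$ satisfies
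\begin{equation}\label{eqn:overlap}
\lim_{N\to\infty}N\,\ee\langle R_{12}^2\rangle=1+\frac1a-\frac1{a^2\beta^2}\Big(1-\int x^2\,\nu_*(\d x)\Big).
\end{equation}
\end{thm}

All three theorems come from one inequality. Call a map $U$ from symmetric matrices to symmetric matrices \emph{equivariant} if $U(OGO^T)=OU(G)O^T$ for all signed permutation matrices $O$, and \emph{isotropic} if this holds for all orthogonal $O$. Averaging over Haar measure gives the isotropic map
\[
U^0(G)=\int O^TU(OGO^T)O\,\d O .
\]
Let $\pi$ be a probability measure which has a log-concave density with respect to $\gamma$ and is invariant under conjugation by signed permutations. Let $T$ be the Brenier map from $\gamma$ to $\pi$, that is, the unique gradient of a convex function with $T_\#\gamma=\pi$. By uniqueness, $T$ is equivariant. By Caffarelli's contraction theorem \cite{caffarelli}, it is $1$-Lipschitz for the Hilbert-Schmidt norm. The measure $\pi^0=(T^0)_\#\gamma$ is orthogonally invariant. We write $\Ent$ for the entropy relative to $\gamma$.

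\begin{thm}[Symmetrization]\label{thm:sym}
For any sequence $\pi=\pi_N$ of such measures and any $\beta\in(0,\infty]$,
\begin{gather}
\Ent(\pi)\ge\Ent(\pi^0)+\frac{N^2}4\,\ee\,\tau\big((T(G)-T^0(G))^2\big),\label{eqn:sym1}\\
\liminf_{N\to\infty}\big(\ee_\pi F_\beta-\ee_{\pi^0}F_\beta\big)\ge0 .\label{eqn:sym2}
\end{gather}
\end{thm}

\subsection{Outline of the paper}

The difficult statement is \eqref{eqn:sym2}. The map $\beta T^0$ is close to $g(G)$ for a polynomial $g$. By convexity of the free energy, it is enough to show that $T-T^0$ is almost orthogonal to a spin correlation matrix $M$ of the model with couplings $g(G)$. At low temperature $M$ can be far too large in Hilbert-Schmidt norm for an argument in $L^2$, and we use two separate properties.

After collecting known results in Section \ref{sec:rmt}, we show in Section \ref{sec:field} that, once averaged over a weak random field, $M$ puts little weight on any subspace of small dimension. In Section \ref{sec:chaos} we show that each Wiener chaos of $M$ is asymptotically isotropic. In Section \ref{sec:sym}, the second property handles the low degree part of $T$ and the first handles the remainder. Theorems \ref{thm:ldp}--\ref{thm:moments} are proved in Section \ref{sec:limit}, and Section \ref{sec:ext} treats other invariant ensembles.

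\section{Random matrix results}\label{sec:rmt}

For a symmetric matrix $A$ and $z\in\rr^N$, set
\[
\Phi(A,z)=\frac1N\log\Big(2^{-N}\sum_\sigma\e^{\frac12\sigma\cdot A\sigma+z\cdot\sigma}\Big),\qquad\Phi(A)=\Phi(A,0),
\]
so that $F_\beta(J)=\Phi(\beta J)/\beta-\tau(J)/2$. The function $\Phi$ is jointly convex, $\frac12$-Lipschitz in $A$ for the operator norm, and $N^{-1/2}$-Lipschitz in $z$.

We use without comment Gaussian concentration, the Poincar\'e inequality, the equivalence of the $L^p$ norms of Gaussian polynomials of bounded degree, and the boundedness of the moments of $\|G\|$. The following is a weak form of eigenvalue rigidity \cite{EYY}.

\begin{thm}[Rigidity]
There is an event $\Omega$, whose complement has probability smaller than any power of $1/N$, on which $\|G\|\le2+N^{-3/5}$ and $|\tau(f(G))-\int f\,\d\rho|\le N^{-3/4}$ for all $f$ that are $1$-Lipschitz on $[-3,3]$.
\end{thm}

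\begin{thm}[Ben Arous, Guionnet \cite{BAG}]\label{thm:bag}
The empirical spectral measure of $G$ satisfies a large deviation principle with speed $N^2$ and good rate function $I$. Moreover, if $I(\nu)<\infty$ and $\eta>0$, then with probability at least $\exp(-N^2(I(\nu)+o(1)))$ each eigenvalue is within $\eta$ of the corresponding quantile of $\nu$.
\end{thm}

The second assertion is the form in which the lower bound is established in the proof of \cite[Theorem 2.6.1]{AGZ}.

\begin{thm}[{\cite[Theorem 1.1]{OAI}}]\label{thm:oai}
Let $\Lambda_N$ be deterministic diagonal matrices whose empirical spectral measures converge to $\nu$, and whose extreme eigenvalues converge to the edges of its support. If $O$ is Haar distributed, then $\Phi(O\Lambda_NO^T)\to\P(\nu)$ almost surely and in expectation.
\end{thm}

In \cite{OAI} the supremum defining $S$ is over step functions. This makes no difference, as $\ell$ is Lipschitz in $L^1$. By conditioning on the eigenvalues, $\ee\Phi(J)\to\P(\nu)$ also for orthogonally invariant random $J$, provided that the hypotheses hold in probability and $\ee\|J\|^2$ is bounded.

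Call a polynomial $g$ \emph{admissible} if
\begin{equation}\label{eqn:adm}
g'>0\ \text{ on }[-2,2],\qquad s_g:=\int\frac{\rho(\d x)}{g(2)-g(x)}>1 .
\end{equation}
For $\nu=g_\#\rho$, the function $b_\nu$ is then analytic, convex and strictly decreasing on $(0,s_g)\supset(0,1]$.

\begin{lem}\label{lem:mp}
Let $g$ be admissible, $\nu=g_\#\rho$ and $\eps,u>0$. Let $B$ be an $N\times\lfloor\eps N\rfloor$ matrix of independent $N(0,1/N)$ entries, independent of $G$. Then $\ee\Phi(g(G)+u^{-1}BB^T)\to\P(\nu_{\eps,u})$ for a measure $\nu_{\eps,u}$ satisfying
\begin{equation}\label{eqn:mp}
b_{\nu_{\eps,u}}(x)=\min_{0<v\le x,\ v<u}\Big\{b_\nu(v)+\frac{\eps}{u-v}\Big\},\qquad0<x\le1 .
\end{equation}
\end{lem}

\begin{proof}
The spectral measure converges to the free convolution $\nu_{\eps,u}$ of $\nu$ with a Marchenko-Pastur law. There are no outliers, by strong asymptotic freeness of the GOE and deterministic matrices \cite{FSW}, applied conditionally on $B$. So Theorem \ref{thm:oai} applies.

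Let $k(v)$ be the expression in braces. It is strictly convex on $(0,\min(u,s_g))$. Let $(0,v_c)$ be the maximal interval on which it decreases. By additivity of the $R$-transform, the Stieltjes transform of $\nu_{\eps,u}$ equals $k^{-1}$ near $+\infty$. A Stieltjes transform is singular at the top of the support, while $k^{-1}$ is analytic on $(k(v_c),\infty)$. Hence the equality holds on this whole interval, and $b_{\nu_{\eps,u}}=k$ on $(0,v_c)$. If $v_c>1$ we are done. Otherwise $k'(v_c)=0$, so $k(v_c)$ is the top of the support and $b_{\nu_{\eps,u}}=k(v_c)$ on $[v_c,1]$.
\end{proof}

\section{Response to a random field}\label{sec:field}

In this section and the next, $g$ is a fixed admissible polynomial and $\nu=g_\#\rho$. Let $z\sim N(0,\delta\,\mathrm{Id})$ be independent of $G$, let $\langle\cdot\rangle$ be the Gibbs average associated with $\Phi(g(G),z)$, and define
\begin{equation}\label{eqn:M}
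M(G)=\ee_z\langle\sigma\sigma^T\rangle .
\end{equation}
This map is equivariant, and its values are positive semidefinite with unit diagonal. The functions $f_N(\delta)=\ee\Phi(g(G),z)$ are $\frac12$-Lipschitz in $\delta$. We work along a subsequence on which they converge locally uniformly to a function $f$. Note that $f(0)=\P(\nu)$.

\begin{prop}\label{prop:normal}
For each $\alpha>0$ there are $\delta\in(0,\alpha)$ and $\eps_0>0$ such that
\[
\limsup_{N\to\infty}\ \ee\sup_{\tau(Q)\le\eps_0}\tau(M(G)Q)\le\alpha ,
\]
where the supremum is over orthogonal projections $Q$.
\end{prop}

\subsection{The minimizer starts at zero}

Let $\A(p)$ be the functional minimized in \eqref{eqn:P}. It is lower semicontinuous on a compact subset of $L^1$, so its minimizers form a nonempty compact set. The next lemma is the analogue for invariant models of a theorem of Auffinger and Chen \cite{AC}, that the Parisi measure at zero field has the origin in its support.

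\begin{lem}\label{lem:zero}
Every minimizer $p$ of $\A$ satisfies $p(0+)=0$.
\end{lem}

We recall some standard properties of \eqref{eqn:pde}; see \cite{AC}. The function $\Psi(u,\cdot)$ is even, with $|\Psi_y|\le1$ and $0<\Psi_{yy}\le1$. Let $X$ be the diffusion started at $0$ with drift $\zeta\Psi_y$ and unit diffusion coefficient, and let $\Theta(u)=\ee\Psi_y(u,X_u)^2$. Then $\Theta(0)=0$, $\Theta\le1$ and $0<\Theta'\le1$. Moreover,
\begin{equation}\label{eqn:dl}
\frac{\d}{\d t}\ell\big(h+t(\tilde h-h)\big)\Big|_{t=0+}=-\frac12\int_0^1\Theta(h)\,(\tilde h-h).
\end{equation}
This is computed for step functions in \cite[Section 2]{CIM}, and extends by continuity.

\begin{proof}[Proof of Lemma \ref{lem:zero}]
By \eqref{eqn:dl}, $\ell(h)+\frac12\int h$ is nondecreasing in $h$. Replace $h$ by $h(r)$ on $(0,r]$ and by $H$ on $(r,1)$, solve \eqref{eqn:pde} by the Cole-Hopf transform, and use $\cosh y\le\e^{|y|}$. This gives
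\begin{equation}\label{eqn:coercive}
\ell(h)+\frac12\int_0^1ph\le\sqrt{h(r)}+\frac{\log2}r-\frac{h(r)}2\int_r^1(1-p)
\end{equation}
for all $p$, $h$ and $r\in(0,1)$. Constant functions $h$ show that $S(1)=\infty$. So for a minimizer $p$ we have $q:=p(0+)<1$, and we can fix $r_0>0$ with $\int_{r_0}^1(1-p)>0$.

Suppose that $q>0$. For small $s>0$, define $\eta>0$ by $\int_s^1(q+\eta-p)_+=sq/2$. Then $\eta\to0$ as $s\to0$. Let
\[
p_s=0\ \text{ on }(0,s],\qquad p_s=\max(p,q+\eta)\ \text{ on }(s,1).
\]
Thus $p_s=q+\eta$ on an interval $(s,s')$, and $p_s=p$ on $(s',1)$. We will show that $\A(p_s)<\A(p)$ for some $s$.

The difference $D_{p_s}(r)-D_p(r)$ is $O(s)$. It vanishes for $r\ge q+o(1)$, and equals $s(q/2-r)+o(s)$ on $[0,q]$. On $[0,q]$ the function $D_p$ is a constant in $(0,1)$, near which $R_\nu$ is smooth. Since $\int_0^q(q/2-r)\,\d r=0$, the second term of $\A$ changes by $o(s)$.

To estimate $S(p_s)$, let $h$ maximize $\ell(h)+\frac12\int p_sh$ among nondecreasing functions with values in $[0,H]$. Choose $H\ge1$ so large that the maximum is at least $S(p_s)-s^2$. The maximum is nonnegative, so \eqref{eqn:coercive} gives $h(r_0)\le C$ uniformly in $s$.

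By \eqref{eqn:dl}, $h$ also maximizes the linear functional $\tilde h\mapsto\int(p_s-\Theta(h))\tilde h$. Decomposing $\tilde h$ into level sets, we see that for almost every $u\in(0,H)$ the point $t=\zeta(u)$ maximizes $\int_t^1(p_s-\Theta(h))$ over $[0,1]$. As $h(t-)\le u\le h(t+)$, it follows that
\[
p_s(t-)\le\Theta(u)\ \text{ if }t>0,\qquad\Theta(u)\le p_s(t+)\ \text{ if }t<1 .
\]
Set $h_0=\sup\{u\le H:\Theta(u)<q+\eta\}$. These inequalities force $\zeta=s$ on $(0,h_0)$ and $\zeta\ge s'$ beyond $h_0$. In other words, $h=0$ on $(0,s)$ and $h=h_0$ on $(s,s')$. Also $q\le h_0\le C$, because $\Theta(u)\le u$ and $h_0\le h(r_0)$.

Use $\max(h,h_0)$ as a trial function for $S(p)$. With $\psi=\Psi(h_0,\cdot)$ and $Y\sim N(0,h_0)$, we obtain
\begin{align*}
S(p_s)-S(p)&\le s^2+\frac1s\log\ee\,\e^{s\psi(Y)}-\ee\psi(Y)+\frac{h_0}2\Big(\frac{sq}2-\int_0^sp\Big)\\
&\le\frac s2\Big(\Var\psi(Y)-\frac{qh_0}2\Big)+O(s^2).
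\end{align*}
The law of $X_{h_0}$ is that of $Y$ tilted by $\e^{s\psi}$, so $\ee\psi'(Y)^2=\Theta(h_0)+O(s)\le q+o(1)$.

Along a sequence $s\to0$, the numbers $h_0$ converge to some $h_*>0$, and $\psi-\psi(0)$ converges locally in $C^1$ to an even Lipschitz function $\psi_*$. For $Y_*\sim N(0,h_*)$, the Hermite expansion of an even function gives
\[
\Var\psi_*(Y_*)\le\frac{h_*}2\,\ee\psi_*'(Y_*)^2\le\frac{qh_*}2 .
\]
Equality in the first step forces $\psi_*$ to be quadratic, hence constant, and then the second step is strict. So $S(p_s)\le S(p)-cs$ along the sequence, for some $c>0$. This contradicts minimality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:normal}}

We show that no small shift of the field gains much free energy, even if the shift is chosen with knowledge of $G$. Set
\[
f_N(\delta,t)=\ee\sup_{|m|=\sqrt N}\ee_z\Phi(g(G),z+tm).
\]
By convexity and symmetry, $f_N(\delta,t)\ge f_N(\delta)$. The next lemma compares these quantities with the invariant models of Lemma \ref{lem:mp}.

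\begin{lem}\label{lem:hidden}
For $\delta,\eps,u>0$,
\begin{align}
\limsup_{N\to\infty}f_N(\delta,\sqrt{\delta\eps})&\le\P(\nu_{\eps,u})+u\delta/2,\label{eqn:hid1}\\
\limsup_{\eps\to0}\P(\nu_{\eps,u})&\le\sup_{\delta\ge0}\{f(\delta)-u\delta/2\}.\label{eqn:hid2}
\end{align}
\end{lem}

\begin{proof}
We use the identity
\begin{equation}\label{eqn:legendre}
\frac1{2u}|B^T\sigma|^2=\max_y\Big\{\sigma\cdot By-\frac u2|y|^2\Big\}.
\end{equation}
For \eqref{eqn:hid1}, let $m=m(G)$ attain the supremum, put $e=m/\sqrt N$, and take $y=\sqrt{\delta N}B^Te/|B^Te|$. The component of $By$ along $e$ is $\sqrt\delta\,|B^Te|\,m$, and $|B^Te|\to\sqrt\eps$ in $L^2$. The orthogonal component is an independent Gaussian vector of covariance $\delta(\mathrm{Id}-ee^T)$. Thus $By=z+\sqrt{\delta\eps}\,m$ up to an error of expected length $o(\sqrt N)$. This proves \eqref{eqn:hid1}.

For \eqref{eqn:hid2}, we may assume $\|B\|\le3$, which fails with exponentially small probability. The maximizer in \eqref{eqn:legendre} then lies in the ball of radius $3\sqrt N/u$. This ball has a $\sqrt{\eps N}$-net $\mathcal Y$ with $N^{-1}\log|\mathcal Y|\le\omega:=\eps\log(1+6/(u\sqrt\eps))$. Therefore
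\[
\Phi(g(G)+u^{-1}BB^T)\le\max_{y\in\mathcal Y}\Big\{\Phi(g(G),By)-\frac{u|y|^2}{2N}\Big\}+\frac{u\eps}2+\omega .
\]
For fixed $y$, the vector $By$ has the law of $z$ with $\delta=|y|^2/N\le9/u^2$. By Gaussian concentration, replacing each term by its expectation in $B$ changes the expected maximum by at most $C_u\sqrt\omega$. Finally, $\ee_z\Phi(g(G),z)$ has variance $O(1/N)$ and is $\frac12$-Lipschitz in $\delta$. So it converges to $f(\delta)$ uniformly on bounded intervals, in $L^1$. Now let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{lem}\label{lem:response}
For each $\alpha>0$ there are $\delta\in(0,\alpha)$ and $t>0$ with $\limsup_N f_N(\delta,t)\le f(\delta)+\alpha t$.
\end{lem}

\begin{proof}
Choose a minimizer $p$ of $\A$ for which $\chi:=D_p(0)$ is smallest. By Lemma \ref{lem:zero},
\begin{equation}\label{eqn:strict}
\chi>0,\qquad D_p(r)<\chi\ \text{ for all }r>0 .
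\end{equation}
For $0<u<\chi$, define the continuous nonnegative functional
\[
\B_u(\tilde p)=\frac12\int_{\{D_{\tilde p}>u\}}\big(b_\nu(u)-b_\nu(D_{\tilde p}(r))\big)\,\d r .
\]
By \eqref{eqn:mp}, $b_{\nu_{\eps,u}}(x)$ decreases to $b_\nu(\min(x,u))$ as $\eps\to0$, and $b_{\nu_{\eps,u}}-b_\nu$ is bounded on $(0,1]$. Hence
\begin{equation}\label{eqn:sandwich}
\min(\A+\B_u)\le\lim_{\eps\to0}\P(\nu_{\eps,u})\le f(0)+\B_u(p).
\end{equation}
The minimum on the left is attained. It is strictly larger than $f(0)$, since $\B_u$ is positive at every minimizer of $\A$.

Let $\kappa>0$ be small. By \eqref{eqn:hid2} and \eqref{eqn:sandwich} with $u=\chi-\kappa$, there is $\delta=\delta(\kappa)>0$ such that
\begin{equation}\label{eqn:flow}
f(\delta)\ge f(0)+(\chi-\kappa)\delta/2 .
\end{equation}
By \eqref{eqn:hid1} and \eqref{eqn:sandwich} with $u=\chi-2\kappa$, we also have $f(\delta)\le f(0)+(\chi-2\kappa)\delta/2+\B_{\chi-2\kappa}(p)$. Consequently
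\[
\kappa\delta/2\le\B_{\chi-2\kappa}(p)\le C\kappa\,|\{r:D_p(r)>\chi-2\kappa\}|,
\]
and \eqref{eqn:strict} shows that $\delta\to0$ as $\kappa\to0$.

Now take $u=\chi+\kappa$. Choosing $v=x$ in \eqref{eqn:mp} and the trial function $p$ in \eqref{eqn:P} gives
\[
\P(\nu_{\eps,u})\le f(0)+\frac{\eps K}2,\qquad K=\int_0^1\frac{\d r}{\chi+\kappa-D_p(r)} .
\]
Set $\eps=\kappa\delta/K$ and $t=\sqrt{\delta\eps}$. From \eqref{eqn:hid1} and \eqref{eqn:flow},
\[
\limsup_Nf_N(\delta,t)-f(\delta)\le\frac{\eps K}2+\kappa\delta=\frac32\sqrt{\kappa K}\;t .
\]
By \eqref{eqn:strict} and dominated convergence, $\kappa K\to0$ as $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
Take $\delta$ and $t$ from Lemma \ref{lem:response}, with $\alpha/4$ in place of $\alpha$. Fix $G$ and a projection $Q$ with $0<\tau(Q)\le\eps_0$. The range of $Q$ contains a set of at most $5^{\eps_0N}$ vectors $m$ of length $\sqrt N$ such that
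\[
\max_m m\cdot\sigma\ge\tfrac12\sqrt N|Q\sigma|\ge\tfrac12|Q\sigma|^2\qquad\text{for all }\sigma .
\]
By Jensen's inequality,
\[
\frac t{2N}\langle|Q\sigma|^2\rangle\le\frac1N\log\Big\langle\sum_m\e^{tm\cdot\sigma}\Big\rangle\le\max_m\Phi(g(G),z+tm)-\Phi(g(G),z)+\eps_0\log5 .
\]
Take the expectation in $z$. By Gaussian concentration, exchanging it with the maximum costs at most $\sqrt{2\delta\eps_0\log5}$. Bounding the maximum by the supremum over all $|m|=\sqrt N$ removes the dependence on $Q$, and so
\[
\ee\sup_Q\tau(MQ)\le\frac2t\big(f_N(\delta,t)-f_N(\delta)+C\sqrt{\eps_0}\big).
\]
It remains to choose $\eps_0$ small.
\end{proof}

\section{Chaos expansion of the correlation matrix}\label{sec:chaos}

For a matrix-valued function $U$ of $G$, write $\|U\|_2^2=\ee\tau(U^2)$, and let $\Pi_dU$ be its entrywise projection on the $d$th Wiener chaos. The map $U\mapsto U^0$ is an orthogonal projection for this norm. It commutes with $\Pi_d$ and preserves positive semidefiniteness. Constants in this section do not depend on $N$.

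\subsection{Delocalization}

\begin{lem}\label{lem:deloc}
For every polynomial $\psi$ and integer $n\ge1$, the moments $\ee\langle(\psi(G)\sigma)_1^{2n}\rangle$ are bounded in $N$.
\end{lem}

\begin{proof}
We may assume $\int\psi\,\d\rho=0$. We integrate by parts along a vector field that changes only the first row and column of $g(G)$.

Let $k(x,y)$ be smooth, symmetric and compactly supported, and equal to $(x-y)/(g(x)-g(y))$ near $[-2,2]^2$. For $\xi\in C_c^\infty(\rr)$ to be chosen, put $\kappa(x,y)=k(x,y)\xi(y)$. Fix $\sigma$, let $(\lambda_a,u_a)$ be the eigenpairs of $G$, and define
\[
X=Y+Y^T,\qquad Y=\sum_{a,b}\kappa(\lambda_a,\lambda_b)\,(u_a\cdot e_1)(u_b\cdot\sigma)\,u_au_b^T .
\]
Then $X$ is a smooth function of $G$ with Hilbert-Schmidt norm $O(\sqrt N)$. On $\Omega$, the derivative of $g(G)$ in the direction $X$ is
\begin{equation}\label{eqn:row}
\partial_Xg(G)=e_1v^T+ve_1^T,\qquad v=\xi(G)\sigma .
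\end{equation}
If $\rho_N$ denotes the empirical spectral measure, then $\operatorname{div}X=(\phi_N(G)\sigma)_1$, where
\[
\phi_N(x)=N\int\frac{2\kappa(x,x)-\kappa(x,y)-\kappa(y,x)}{x-y}\,\rho_N(\d y)+\frac{\d}{\d x}\kappa(x,x).
\]
For $\kappa=x^iy^j$ this follows from the identity $\sum_EEAE=\frac12(A^T+(\tr A)\mathrm{Id})$, where $E$ runs over an orthonormal basis of the symmetric matrices. The general case follows by approximation. Hence, on $\Omega$,
\begin{equation}\label{eqn:score}
\frac N2\tr(GX)-\operatorname{div}X=N\big((\psi_\xi(G)\sigma)_1+O(1)\big),
\end{equation}
where $\psi_\xi$ is the smooth function
\[
\psi_\xi(x)=x\kappa(x,x)-\int\frac{2\kappa(x,x)-\kappa(x,y)-\kappa(y,x)}{x-y}\,\rho(\d y).
\]
On $(-2,2)$ we have $\mathrm{p.v.}\int\rho(\d y)/(x-y)=x/2$, and therefore
\begin{equation}\label{eqn:psixi}
\psi_\xi(x)=\mathrm{p.v.}\int\frac{\xi(x)+\xi(y)}{g(x)-g(y)}\,\rho(\d y).
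\end{equation}

We now solve $\psi_\xi=\psi$ on $[-2,2]$. Similar equations arise in the transport approach to $\beta$-ensembles \cite{BFG}. Write $C_\xi(w)=\int\xi(y)(w-g(y))^{-1}\rho(\d y)$. The function $C_1$ has no zeros off $g([-2,2])$. Its boundary value at $g(x)+\i0$ is
\[
c(x)=\tfrac12k(x,x)\big(x-\i\sqrt{4-x^2}\big)+r(x),\qquad r(x)=\int\frac{k(x,y)-k(x,x)}{x-y}\,\rho(\d y).
\]
This is nonzero on $[-2,2]$: in the interior it is not real, and at $x=\pm2$ the integrand defining $C_1$ has a constant sign. Also $|c|^2=k(x,x)^2+xk(x,x)r+r^2$ is smooth.

The ratio $C_\psi/C_1$ is analytic off the interval, continuous up to it from each side, and vanishes at infinity because $\int\psi\,\d\rho=0$. It is therefore the Cauchy transform of its jump. Computing the jump gives $C_\psi/C_1=C_\xi$ with
\[
\xi(x)=\frac1{|c(x)|^2}\int\frac{\psi(x)-\psi(y)}{g(x)-g(y)}\,\rho(\d y),
\]
which we extend to a function in $C_c^\infty(\rr)$. Taking imaginary parts of the boundary values in $C_\xi C_1=C_\psi$, and comparing with \eqref{eqn:psixi}, gives $\psi_\xi=\psi$ on $[-2,2]$.

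On $\Omega$ we then have $\|\psi_\xi(G)-\psi(G)\|\le CN^{-3/5}$. So the right side of \eqref{eqn:score} is $N(w+O(1))$, with $w=(\psi(G)\sigma)_1$. Let $\mu(\sigma)$ be the Gibbs weight. Gaussian integration by parts gives
\[
\ee\Big[\Big(\frac N2\tr(GX)-\operatorname{div}X\Big)w^{2n-1}\mu(\sigma)\Big]=\ee\,\partial_X\big(w^{2n-1}\mu(\sigma)\big).
\]
On $\Omega$ we have $|\partial_Xw|\le CN$, and $|\partial_X\log\mu(\sigma)|\le CN$ by \eqref{eqn:row}. Off $\Omega$, all terms are bounded by $\mu(\sigma)$ times a polynomial in $N$ and $\|G\|$. Summing over $\sigma$ yields
\[
\ee\langle w^{2n}\rangle\le C\,\ee\langle|w|^{2n-1}+w^{2n-2}\rangle+o(1),
\]
and H\"older's inequality completes the proof.
\end{proof}

\subsection{Isotropy of each chaos}

Products of normalized Hermite polynomials in the standardized entries of $G$ form an orthonormal basis $(H_\Gamma)$, indexed by multigraphs $\Gamma$ with vertices in $\{1,\dots,N\}$. Loops are allowed, and isolated vertices are not counted. Let $U$ be equivariant. Sign changes show that $U_{12}$ involves only graphs whose vertices of odd degree are exactly $1$ and $2$. These two vertices are then connected. Graph expansions of this kind go back to \cite{ALR}, and the use of Hermite coefficients at low temperature is close to Chatterjee's approach to superconcentration \cite{chatterjee}.

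\begin{prop}\label{prop:chaos}
For each $d$, we have $\|\Pi_d(M-M^0)\|_2\le CN^{-1/2}$.
\end{prop}

\begin{proof}
Since $\Pi_0M=\mathrm{Id}$, let $d\ge1$. Then $\Pi_dM$ has zero diagonal. Every derivative of positive order of $\sigma\cdot g(G)\sigma$ in the entries of $G$ is a polynomial, with a bounded number of terms, in quantities $(G^a\sigma)_i$ and $(G^a)_{ij}$. By Lemma \ref{lem:deloc}, the derivatives of $M_{12}$ of order $d$ are bounded in $L^1$. Integration by parts then gives
\[
|\ee M_{12}H_\Gamma|\le CN^{-d/2}\qquad\text{if $\Gamma$ has $d$ edges.}
\]
There are $O(N^{v-2})$ such graphs with $v$ vertices including $1$ and $2$. Those with $v\le d$ thus contribute $O(N^{-2})$ to $\ee(\Pi_dM_{12})^2$. Summing degrees gives $v\le d+1$, with equality only if $\Gamma$ is the disjoint union of a path from $1$ to $2$ and of cycles, possibly of length one or two.

Fix the length $j$ of the path and the lengths $l_1,\dots,l_n$ of the cycles. All graphs of this type have the same coefficient. Consider the isotropic map
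\[
A=\Pi_d\big(G^j\,\tr G^{l_1}\cdots\tr G^{l_n}\big).
\]
Expand $A_{12}$ as a sum over $d-1$ indices. The terms whose indices are distinct and different from $1,2$ add up to $cN^{-d/2}\sum H_\Gamma$. Here the sum is over the graphs of the given type, and $c>0$ does not depend on $N$. The other terms involve graphs with $v\le d$, with coefficients $O(N^{-d/2})$. The same count gives $\ee A_{11}^2=O(N^{-1})$.

Hence some linear combination $\tilde A$ of these maps, with bounded coefficients, satisfies $\ee(\Pi_dM-\tilde A)_{12}^2=O(N^{-2})$ and $\ee\tilde A_{11}^2=O(N^{-1})$. So $\Pi_dM$ is within distance $O(N^{-1/2})$ of the space of isotropic maps.
\end{proof}

We will apply this to squares of polynomials, for which we need a norm bound better than $N^{1/2}$.

\begin{lem}\label{lem:square}
If $U$ is an equivariant polynomial of bounded degree with $\|U\|_2\le C$, then $\|U^2\|_2=O(N^{3/8})$.
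\end{lem}

\begin{proof}
Let $W=U^2$. Since $\ee W_{11}=\|U\|_2^2$ and $W\ge0$, the entries of $W$ have bounded moments. By permutation symmetry, the coefficient of $H_\Gamma$ in $W_{12}$ is $O(N^{-v/2})$, where $v$ now counts the vertices other than $1$ and $2$.

Expand $\ee W_{12}W_{23}W_{31}$ as a sum over triples $(\Gamma_1,\Gamma_2,\Gamma_3)$, with corresponding counts $v_1,v_2,v_3$. In a nonzero term, each edge of each graph occurs in another graph. If the triple has $n$ vertices outside $\{1,2,3\}$, it follows that $v_1+v_2+v_3\ge2n$.

If equality held, every vertex of $\Gamma_1$ would belong to exactly one other graph, and adjacent vertices would belong to the same one. This is impossible, since $1\in\Gamma_3$ and $2\in\Gamma_2$ are connected in $\Gamma_1$. There are $O(N^n)$ triples for each $n$, so $\ee W_{12}W_{23}W_{31}=O(N^{-1/2})$. Thus $\ee\tr W^3=O(N^{5/2})$, and
\[
\ee\tr W^2\le(\ee\tr W)^{1/2}(\ee\tr W^3)^{1/2}=O(N^{7/4}).\qedhere
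\]
\end{proof}

\subsection{Smoothing}

Fix $t>0$ and write $G=\e^{-t}G'+\sqrt{1-\e^{-2t}}\,G''$, with $G'$ and $G''$ independent GOE matrices. Define two positive linear functionals by
\begin{equation}
\varphi(U)=\ee\,\tau\big(M(G')U(G)\big),\qquad\varphi^0(U)=\varphi(U^0).
\end{equation}

\begin{prop}\label{prop:poly}
Let $U$ be as in Lemma \ref{lem:square}. Then $\varphi(U)-\varphi^0(U)\to0$, and
\[
\max\{\varphi(U^2),\varphi^0(U^2)\}\le C_t\|U\|_2^2+o(1),\qquad C_t=\sum_{j\ge0}(j+1)(j+2)\e^{-jt}.
\]
\end{prop}

\remark It is essential that $C_t$ depends neither on the degree of $U$ nor on the field strength $\delta$.

\begin{proof}
For a polynomial $W$ of bounded degree, Proposition \ref{prop:chaos} gives
\[
|\varphi(W)-\varphi^0(W)|=\Big|\sum_d\e^{-dt}\,\ee\tau\big(\Pi_d(M-M^0)\,W\big)\Big|\le CN^{-1/2}\|W\|_2 .
\]
This tends to zero for $W=U$, and for $W=U^2$ by Lemma \ref{lem:square}. It remains to bound $\varphi(W)$ for $W=(U^2)^0$.

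Let $q_j$ be the orthonormal polynomials of $\rho$, so that $|q_j|\le j+1$ on $[-2,2]$. By the first fundamental theorem of invariant theory \cite{procesi}, the isotropic polynomial $W$ has the form $\sum_{j\le\deg W}c_j(G)q_j(G)$ with scalar coefficients $c_j$. Put $w=\tau(W)$. Then $\ee w=\|U\|_2^2$, and $\ee w^2$ is bounded.

On $\Omega$, the Gram matrix of the $q_j(G)$ with respect to $\tau$ is the identity up to $o(1)$. Since $W\ge0$, we also have $|\tau(q_j(G)W)|\le(j+1+o(1))w$ there. Hence $|c_j|\le(j+2)w$ on $\Omega$ for large $N$. Off $\Omega$ we use $\|W\|\le Nw$. This gives
\begin{equation}\label{eqn:phiW}
\varphi(W)\le\sum_{j\le\deg W}(j+2)\,\ee\big[w\,|\tau(M(G')q_j(G))|\big]+o(1).
\end{equation}
We claim that, in $L^2$,
\begin{equation}\label{eqn:ou}
\tau(M(G')q_j(G))=\e^{-jt}\tau(M(G')q_j(G'))+o(1).
\end{equation}
The trace on the right is at most $\|q_j(G')\|\le j+1+o(1)$ in absolute value, so \eqref{eqn:phiW} and \eqref{eqn:ou} prove the proposition.

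Given $G'$, the left side of \eqref{eqn:ou} has variance $O(1/N)$ on average, by the Poincar\'e inequality and $\tr M^2\le N^2$. To find its conditional mean, apply the Ornstein-Uhlenbeck generator $\mathcal L=\frac2N\Delta-G\cdot\nabla$. The result $\mathcal Lq_j(G)$ is the function
\[
2\frac{\d}{\d x}\int\frac{q_j(x)-q_j(y)}{x-y}\,\rho_N(\d y)+\frac{q_j''(x)}N-xq_j'(x)
\]
evaluated at $G$. With $\rho$ in place of $\rho_N$ the integral is $q_{j-1}(x)$, and $2q_{j-1}'-xq_j'=-jq_j$. Thus $\ee\|\mathcal Lq_j(G)+jq_j(G)\|^2\to0$, and Duhamel's formula gives \eqref{eqn:ou}.
\end{proof}

\section{Symmetrization}\label{sec:sym}

We now prove Theorem \ref{thm:sym}. Like $T$, the map $T^0$ is a $1$-Lipschitz gradient of a convex function.

\subsection{The entropy}

By the change of variables formula for gradients of convex functions \cite{mccann}, $\det DT>0$ almost everywhere and
\begin{equation}\label{eqn:ent}
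\Ent(\pi)=\ee\Big[\frac N4\big(\tr T(G)^2-\tr G^2\big)-\log\det DT(G)\Big].
\end{equation}
The Jacobian $DT^0(G)$ is an average of orthogonal conjugates of the matrices $DT(OGO^T)$. It is therefore positive definite almost everywhere, and \eqref{eqn:ent} also holds for $\pi^0$ and $T^0$. By concavity, $\ee\log\det DT^0\ge\ee\log\det DT$. Together with $\|T\|_2^2=\|T^0\|_2^2+\|T-T^0\|_2^2$, this proves \eqref{eqn:sym1}.

\subsection{The free energy}

By \eqref{eqn:zeroT} we may assume $\beta<\infty$. By equivariance, $\ee T(G)$ is a multiple of the identity. Subtracting it from $T$ and $T^0$ does not change $F_\beta$, so we assume $\ee T(G)=0$. We pass to a subsequence that realizes the lower limit in \eqref{eqn:sym2}, and extract further subsequences freely.

\begin{lem}\label{lem:T}
We have $\ee\|T(G)\|^2\le C$, and $\|T-\sum_{d\le n}\Pi_dT\|_2^2\le2/n$ for all $n\ge1$. Along a subsequence, there is a nondecreasing $1$-Lipschitz function $g_*$, constant on each side of $[-2,2]$, such that
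\begin{equation}\label{eqn:gstar}
\ee\|T^0(G)-g_*(G)\|^2\to0 .
\end{equation}
\end{lem}

Limits of Brenier maps for invariant matrix models are the subject of \cite{GS}. The statement we need is elementary.

\begin{proof}
For each unit vector $v$, the variable $v\cdot T(G)v$ is centered and $1$-Lipschitz in $G$. Gaussian concentration and a net argument bound $\ee\|T(G)\|^2$. Next,
\[
\sum_dd\,\|\Pi_dT\|_2^2=\frac2{N^2}\ee\tr(DT^2)\le2,
\]
because $DT$ is a contraction on a space of dimension $N(N+1)/2$.

Let $G=\sum_a\lambda_au_au_a^T$ with $\lambda_1>\dots>\lambda_N$. Isotropy under the reflections $u_a\mapsto-u_a$ shows that $T^0(G)=\sum_at_au_au_a^T$. Compare $G$ with the matrix in which $u_a$ and $u_b$ are exchanged. Since $T^0$ is monotone and $1$-Lipschitz, we get
\[
0\le t_a-t_b\le\lambda_a-\lambda_b\qquad\text{for }a<b.
\]
So the $t_a$ are the ordered eigenvalues of $T^0(G)$, and they are $1$-Lipschitz in $G$, as are the $\lambda_a$. By concentration, $\max_a(|t_a-\ee t_a|+|\lambda_a-\ee\lambda_a|)\to0$ in $L^2$.

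Let $g_N$ interpolate linearly between the points $(\ee\lambda_a,\ee t_a)$, and be constant beyond them. These functions are nondecreasing and $1$-Lipschitz. They are uniformly bounded since $\sum_a\ee t_a=0$. Any uniform limit point $g_*$ satisfies \eqref{eqn:gstar}.
\end{proof}

Given $\eps>0$, choose an admissible polynomial $g$ with $|g-\beta g_*|\le\eps$ on $[-2,2]$. To do so, first approximate $\beta g_*$ by a smooth nondecreasing function that is constant near $2$, and then approximate this function by polynomials with positive derivative. By Fatou's lemma, the integral in \eqref{eqn:adm} tends to infinity in the second step.

Given also $t,\alpha\in(0,1)$, take $\delta$ and $\eps_0$ from Proposition \ref{prop:normal}, and define $M$, $\varphi$ and $\varphi^0$ accordingly. Convexity of $\Phi$ at the point $(g(G'),z)$ gives
\[
\Phi(\beta T(G))\ge\Phi(g(G'),z)-\frac{z\cdot\langle\sigma\rangle}N+\frac12\tau\Big(\langle\sigma\sigma^T\rangle\big(\beta T(G)-g(G')\big)\Big).
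\]
We have $\ee_z\Phi(g(G'),z)\ge\Phi(g(G'))$ by Jensen's inequality, and $\ee_z[z\cdot\langle\sigma\rangle]\le\delta N$ by integration by parts. Also $\ee\|\beta T^0(G)-g(G)\|\le\eps+o(1)$ and $\ee\|g(G)-g(G')\|\le C_g\sqrt t$. Therefore
\begin{equation}\label{eqn:key}
\beta\big(\ee_\pi F_\beta-\ee_{\pi^0}F_\beta\big)\ge\frac\beta2\big(\varphi(T)-\varphi^0(T)\big)-\alpha-\eps-C_g\sqrt t-o(1).
\end{equation}

Write $T=U+Y$ with $U=\sum_{d\le n}\Pi_dT$. By Proposition \ref{prop:poly}, $\varphi(U)-\varphi^0(U)\to0$. Let $Q$ be the spectral projection of $Y$ on the eigenvalues of modulus greater than $n^{-1/4}$. By Lemma \ref{lem:T}, $\ee\tau(Q)\le2n^{-1/2}$.

Let $\varphi'$ be either $\varphi$ or $\varphi^0$. Proposition \ref{prop:normal} and Markov's inequality give
\[
\varphi'(Q)\le\alpha+\frac2{\eps_0\sqrt n}+o(1).
\]
For $\varphi^0$, one applies this argument to each projection $O^TQ(OGO^T)O$ and integrates over $O$. Next, $Y^2\le2T^2+2U^2$ and $\|U\|_2\le\|T\|_2\le C$. So Proposition \ref{prop:poly} gives $\varphi'(Y^2)\le C_t'+o(1)$, with $C_t'$ depending only on $t$. By the Cauchy-Schwarz inequality,
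\[
|\varphi'(Y)|\le n^{-1/4}+\varphi'(Y^2)^{1/2}\varphi'(Q)^{1/2}.
\]
Letting $N\to\infty$ and then $n\to\infty$, we find
\[
\limsup_N|\varphi(T)-\varphi^0(T)|\le2\sqrt{C_t'\alpha}.
\]
Insert this in \eqref{eqn:key}, and send $\alpha$, $t$ and $\eps$ to zero, in this order. This proves \eqref{eqn:sym2}. \qed

\section{Existence of the limit}\label{sec:limit}

We prove Theorems \ref{thm:ldp}--\ref{thm:moments} together. For the first two, let $\vartheta=0$ on $(-\infty,x]$ and $\vartheta=+\infty$ on $(x,\infty)$. For the third, let $\vartheta(y)=a\beta y$. In both cases $\vartheta$ is convex, nondecreasing and lower semicontinuous. Set
\[
L_N=-\frac1{N^2}\log\ee\,\e^{-N^2\vartheta(F_\beta(G))},\qquad L=\inf_\nu\big\{I(\nu)+\vartheta(P_\beta(\nu))\big\}.
\]

\subsection{The variational problem}

Every $\nu$ equals $g_\#\rho$ for a bounded nondecreasing $g$, unique almost everywhere. The map $g\mapsto I(g_\#\rho)$ is strictly convex where finite, because $g(x)^2$ is strictly convex in $g$ and $-\log(g(x)-g(y))$ is convex for $x>y$. The map $g\mapsto P_\beta(g_\#\rho)$ is also convex. Indeed, by Theorem \ref{thm:oai} it is the limit of $\ee F_\beta(Og(\Lambda_N)O^T)$, where $\Lambda_N$ is the diagonal matrix of the $i/(N+1)$-quantiles of $\rho$. Hence $L$ has at most one minimizer.

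Since $F_\beta(0)=0$, convexity also shows that the dilation $\nu^s$ by $s\in(0,1)$ satisfies $P_\beta(\nu^s)\le sP_\beta(\nu)$. In particular $L<\infty$. As $I(\nu^s)\to I(\nu)$ when $s\to1$, in the first case the infimum may be restricted to measures with $P_\beta(\nu)<x$.

\subsection{Matching bounds}

Fix $\nu$ with $I(\nu)<\infty$, and $\eta>0$. The eigenvectors of $G$ are Haar distributed and independent of the eigenvalues, and $F_\beta$ is $1$-Lipschitz in operator norm. So, conditionally on the event in Theorem \ref{thm:bag}, we have $F_\beta(G)\le P_\beta(\nu)+2\eta$ with probability tending to one, by Theorem \ref{thm:oai}. It follows that
\begin{equation}\label{eqn:upper}
\limsup_NL_N\le L .
\end{equation}

Conversely, let $\pi$ be proportional to $\e^{-N^2\vartheta(F_\beta)}\gamma$. It satisfies the assumptions of Theorem \ref{thm:sym}. Its Brenier map is centered, since $F_\beta$ does not depend on the diagonal. By Jensen's inequality and \eqref{eqn:sym1},
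\begin{equation}\label{eqn:lower}
L_N=\ee_\pi\vartheta(F_\beta)+\frac{\Ent(\pi)}{N^2}\ge\vartheta(\ee_\pi F_\beta)+\frac{\Ent(\pi^0)}{N^2}+\frac14\|T-T^0\|_2^2 .
\end{equation}
From any subsequence, extract a further one along which \eqref{eqn:gstar} holds, and put $\nu_*=(g_*)_\#\rho$. By \eqref{eqn:sym2} and Theorem \ref{thm:oai},
\[
\liminf_N\ee_\pi F_\beta\ge P_\beta(\nu_*).
\]
Let $E$ be the event that the spectral measure lies in a given closed neighborhood of $\nu_*$. Then $\pi^0(E)\to1$, and
\[
\Ent(\pi^0)\ge-\pi^0(E)\log\gamma(E)-\log2 .
\]
Applying Theorem \ref{thm:bag} and shrinking the neighborhood, we get $\liminf_NN^{-2}\Ent(\pi^0)\ge I(\nu_*)$.

The sum of the first two terms on the right of \eqref{eqn:lower} therefore has lower limit at least $\vartheta(P_\beta(\nu_*))+I(\nu_*)\ge L$. Comparing with \eqref{eqn:upper}, we conclude that $L_N\to L$, that $\nu_*$ is the minimizer, and that $\|T-T^0\|_2\to0$. By uniqueness, $g_*$ does not depend on the subsequence, so these limits hold along the full sequence. The coupling $J=T(G)$ gives \eqref{eqn:coupling}.

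\subsection{The overlap}

It remains to prove \eqref{eqn:overlap}. Let $J$ have law proportional to $Z_\beta^{-aN}\gamma$, and put $c=\langle\sigma_1\sigma_2\rangle$. The derivative of $\log Z_\beta$ in $J_{12}$ is $\beta c$, and that of $c$ is $\beta(1-c^2)$. Two integrations by parts give
\[
N\ee J_{12}^2=1-a\beta N\,\ee[J_{12}c],\qquad N\ee[J_{12}c]=\beta-\beta(1+aN)\,\ee c^2 .
\]
By \eqref{eqn:coupling}, $N\ee J_{12}^2\to\int x^2\,\nu_*(\d x)$. Since $N\ee\langle R_{12}^2\rangle=1+(N-1)\ee c^2$, solving for $\ee c^2$ yields \eqref{eqn:overlap}. \qed

\section{Extension to other invariant ensembles}\label{sec:ext}

Let $V\in C^2(\rr)$ satisfy $V''\ge1$. Let $\gamma_V$ have density proportional to $\exp(-\frac N2\tr V(J))$, and let $I_V$ be the functional
\[
\frac12\int V\,\d\nu-\frac12\iint\log|x-y|\,\nu(\d x)\nu(\d y)
\]
minus its minimum.

\begin{thm}
Theorems \ref{thm:ldp} and \ref{thm:cond} hold for couplings drawn from $\gamma_V$, with $I_V$ in place of $I$. In \eqref{eqn:coupling}, the matrix $G$ is still a GOE matrix.
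\end{thm}

\begin{proof}
The function $\tr(V(J)-J^2/2)$ is convex and orthogonally invariant. So the conditioned measure $\pi$ still has a log-concave density with respect to $\gamma$, and \eqref{eqn:sym2} applies. Up to a constant, the entropy relative to $\gamma_V$ is \eqref{eqn:ent} plus $\frac N2\ee\tr(V(T)-T^2/2)$. By Jensen's inequality, this extra term does not increase when $T$ is replaced by $T^0$. Thus \eqref{eqn:sym1} holds for the entropy relative to $\gamma_V$. Theorem \ref{thm:bag} holds for $\gamma_V$ and $I_V$ by \cite[Theorem 2.6.1]{AGZ} and its proof.

The only other change in Section \ref{sec:limit} is that $\ee T(G)=c_N\mathrm{Id}$ need not vanish. Suppose $|c_N|\to\infty$ along a subsequence. By Lemma \ref{lem:T} applied to $T-c_N\mathrm{Id}$, the spectral measure under $\pi^0$ escapes to infinity. Exponential tightness then forces $N^{-2}$ times the entropy of $\pi^0$ to diverge, which contradicts \eqref{eqn:upper} and \eqref{eqn:lower}. So $c_N$ is bounded, and we add a limit point of it to $g_*$.
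\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ALR} M. Aizenman, J. L. Lebowitz, and D. Ruelle. Some rigorous results on the Sherrington-Kirkpatrick spin glass model. \emph{Comm. Math. Phys.} 112, 1987.

\bibitem{AGZ} G. W. Anderson, A. Guionnet, and O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.

\bibitem{AL} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model. arXiv:2609.09103.

\bibitem{AC} A. Auffinger and W.-K. Chen. On properties of Parisi measures. \emph{Probab. Theory Related Fields} 161, 2015.

\bibitem{baiklee} J. Baik and J. O. Lee. Fluctuations of the free energy of the spherical Sherrington-Kirkpatrick model. \emph{J. Stat. Phys.} 165, 2016.

\bibitem{BFG} F. Bekerman, A. Figalli, and A. Guionnet. Transport maps for $\beta$-matrix models and universality. \emph{Comm. Math. Phys.} 338, 2015.

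\bibitem{BDG} G. Ben Arous, A. Dembo, and A. Guionnet. Aging of spherical spin glasses. \emph{Probab. Theory Related Fields} 120, 2001.

\bibitem{BAG} G. Ben Arous and A. Guionnet. Large deviations for Wigner's law and Voiculescu's non-commutative entropy. \emph{Probab. Theory Related Fields} 108, 1997.

\bibitem{caffarelli} L. A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.

\bibitem{chatterjee} S. Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.

\bibitem{CGKLM} H.-B. Chen, A. Guionnet, J. Ko, B. Lacroix-A-Chez-Toine, and J.-C. Mourrat. One-sided large deviations for the ground-state energy of spin glasses. arXiv:2603.06368.

\bibitem{CIM} H.-B. Chen, V. Issa, and J.-C. Mourrat. Free energy of non-convex multi-species spin glasses with centered Ising spins. arXiv:2606.16636.

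\bibitem{DM} D. S. Dean and S. N. Majumdar. Large deviations of extreme eigenvalues of random matrices. \emph{Phys. Rev. Lett.} 97, 2006.

\bibitem{EYY} L. Erd\H{o}s, H.-T. Yau, and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229, 2012.

\bibitem{FSW} Z. Fan, Y. Sun, and Z. Wang. Principal components in linear mixed models with general bulk. \emph{Ann. Statist.} 49, 2021.

\bibitem{guerra} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233, 2003.

\bibitem{GS} A. Guionnet and D. Shlyakhtenko. Free monotone transport. \emph{Invent. Math.} 197, 2014.

\bibitem{HS} B. Huang and M. Sellke. A constructive proof of the spherical Parisi formula. arXiv:2311.15495.

\bibitem{LS} B. Landon and P. Sosoe. Fluctuations of the overlap at low temperature in the 2-spin spherical SK model. arXiv:1905.03317.

\bibitem{MPR} E. Marinari, G. Parisi, and F. Ritort. Replica field theory for deterministic models: II. A non-random spin glass with glassy behaviour. \emph{J. Phys. A} 27, 1994.

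\bibitem{mccann} R. J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.} 128, 1997.

\bibitem{OAI} OpenAI. All-temperature pressure for orthogonally invariant Ising spin glasses. Preprint, September 25, 2026, github.com/openai/math.

\bibitem{OAIscale} OpenAI. The low-temperature Sherrington-Kirkpatrick fluctuation scale. Preprint, September 24, 2026, github.com/openai/math.

\bibitem{PR} G. Parisi and T. Rizzo. Universality and deviations in disordered systems. arXiv:0901.1100.

\bibitem{procesi} C. Procesi. The invariant theory of $n\times n$ matrices. \emph{Adv. Math.} 19, 1976.

\bibitem{SK} D. Sherrington and S. Kirkpatrick. Solvable model of a spin-glass. \emph{Phys. Rev. Lett.} 35, 1975.

\bibitem{talagrand} M. Talagrand. The Parisi formula. \emph{Ann. of Math.} 163, 2006.

\end{thebibliography}
\end{document}
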